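\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{times}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\def\F{\mathcal{F}}
\def\reals{{\mathbb R}}
\def\eps{{\varepsilon}}
\def\diam{\mathop{\mathrm{diam}}}

\title{On Unions of Static and Moving Regions:\\ A Gap Theorem in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\F$ be a family of $n$ semi-algebraic regions of constant description complexity, in general position in $\reals^d$. Their union can have $\Theta(n^d)$ vertices, as a grid of thin slabs shows. We prove, for every $d\geq 2$, that grids are the only obstruction to a much better bound: if $\F$ contains no $m\times\cdots\times m$ grid, for some fixed $m$, then its union has $O(n^{d-1+\eps})$ vertices, for any $\eps>0$. The union complexity of every hereditary class of such families is therefore either $\Theta(n^d)$ or $O(n^{d-1+\eps})$. If the regions move algebraically and form no large grid at any single instant, then their union undergoes only $O(n^{d+\eps})$ discrete changes.
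\end{abstract}

\section{Introduction}\label{Sec:Intro}

\noindent{\bf Unions of regions.}
Let $\F$ be a family of $n$ regions of simple shape in $\reals^d$. A {\it vertex} of their union is a point that lies on $d$ of the boundaries and in no other region. Lower envelopes, Voronoi diagrams, spaces of transversals, and free configuration spaces of robots can all be described by such unions, and the central quantitative question about each of them is how many vertices it has. See \cite{APS,SA} for a survey and a monograph.

The trivial bound is $O(n^d)$. It is attained by $d$ families of thin parallel slabs, one family for each coordinate direction. Much of the work in this area consists of showing that some class of regions, in which this construction cannot be carried out, obeys a bound close to $n^{d-1}$.

\smallskip
\noindent{\bf The static setting: Previous work.}
In the plane, linear or near-linear bounds hold for pseudo-discs \cite{KLPS} and for fat objects \cite{ABES}. In $\reals^3$, near-quadratic bounds hold for Minkowski sums of disjoint convex polyhedra with a fixed convex polyhedron \cite{ArS}, for $\kappa$-round objects \cite{AEKS}, for fat tetrahedra \cite{ES}, and for cylinders \cite{Ezra}. Each proof exploits the geometry of its own class. The main tool available in all dimensions is the $O(n^{d-1+\eps})$ bound of Halperin and Sharir \cite{HS} and Sharir \cite{Sharir} for a single envelope. Its extension to the region between two envelopes was obtained for $d=3$ in \cite{ASS} and for $d=4$ in \cite{KS}.

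Forbidden grids have been studied in the setting where {\it all} intersections are counted, whether or not they are covered by other objects. Fox and Pach \cite{FP} showed that $K_{m,m}$-free string graphs have $O(n)$ edges. Mustafa and Pach \cite{MP} obtained the bound $O(n^{d-1+\eps})$ for $K_{m,\ldots,m}$-free intersection hypergraphs of $(d-1)$-simplices in $\reals^d$; see also \cite{CKS,Do}. These results are the closest in spirit to ours, but they do not apply to unions. For instance, every $d$ of the boundaries in a generic family of halfspaces meet, and the union is small only because almost all the resulting vertices are covered.

\smallskip
\noindent{\bf The kinetic setting: Previous work.}
Moving regions sweep out regions in space-time, and the vertices of the space-time union are the moments at which $d+1$ boundaries meet in an uncovered point. Bounds on these events have also been obtained one class at a time. De Berg, Everett, and Guibas \cite{BEG} proved a near-quadratic bound for polygonal pseudo-discs. Rubin \cite{Rubin} proved one for the Delaunay triangulation of points that move in the plane at unit speed. The length of the latter analysis shows how far a linear static bound can be from a proof of the corresponding kinetic bound.

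\smallskip
\noindent{\bf Our result.}
An {\it $m$-grid} consists of $d$ rows of $m$ regions each, such that for every choice of one region from each row, some point is interior to the $d$ chosen regions and lies in no other region of the rows. We show that a family with no $m$-grid has a union with $O(n^{d-1+\eps})$ vertices, for any fixed $d$, $m$, and $\eps>0$. Apart from general position and bounded description complexity, nothing is assumed about the regions. The exponent $d-1$ is optimal, since it is attained by lower envelopes \cite{SA}.

This has two general consequences. First, union complexity has a {\it gap}: for a class of families closed under taking subfamilies, any upper bound $o(n^d)$ improves itself to $O(n^{d-1+\eps})$. Second, static information suffices for a kinetic bound. If regions in $\reals^d$ depend algebraically on $k$ parameters, and form no $m$-grid for any single value of the parameters, then their union in $\reals^{k+d}$ has $O(n^{k+d-1+\eps})$ vertices. We illustrate these principles with sandwich regions, moving cylinders, rigid motions in $\reals^3$, and static or moving fat objects.

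Our result concerns unions, and does not subsume the bound of \cite{Rubin}. A kinetic Delaunay triangulation corresponds to a union in $\reals^4$, and its near-quadratic bound lies {\it two} powers of $n$ below the trivial one.

\smallskip
\noindent{\bf Proof ingredients.}
We take a family with too many vertices and build a grid near a typical vertex of its union, one row at a time. Suppose that $j$ rows have been built. Each of their transversals, together with $d-j-1$ further fixed regions, defines a curve. The next row has to consist of regions that cross {\it all} of these curves, at points covered by no other region of the grid. We meet these two requirements by two different chargings.

\smallskip
\noindent{\bf Combinatorial charging.}
The first charging is that of Halperin and Sharir \cite{HS,Sharir}, combined as usual with the probabilistic argument of Clarkson and Shor \cite{CS}. It shows that, near a typical vertex, a curve that enters a region soon leaves it. Hence each region covers only a bounded part of each curve, and this lets us keep our crossings uncovered.

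The second charging takes place on the two-dimensional surfaces in which $d-2$ boundaries meet. We sweep each surface and maintain the sorted list of the curves on it, as in a wiring diagram \cite{GP}. While the sweep passes over a typical edge, its $h$ nearest neighbors in the list stay the same, up to $o(h)$ exceptions, for suitable large values of $h$. This forces nearby curves to be crossed by the same regions. Two of our curves whose transversals differ in a single row lie on a common surface, so the planar argument can be applied row after row. In particular, we never decompose a cell of dimension greater than two. Output-sensitive decompositions of general unions are available in $\reals^3$ \cite{AES}, but our argument needs no higher-dimensional analogue of them.

\smallskip
\noindent{\bf The roadmap.}
Section~\ref{Sec:Prelim} states the results and describes the sweep. Section~\ref{Sec:Typical} performs the chargings and selects a typical vertex. Section~\ref{Sec:Fans} contains the planar analysis, and Section~\ref{Sec:Grid} constructs the grid. Moving regions are treated in Section~\ref{Sec:Moving}, and fat objects in Section~\ref{Sec:Fat}.

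\section{Geometric Preliminaries}\label{Sec:Prelim}

\noindent{\bf Regions and vertices.}
Fix $d\geq 2$ and $s$. A {\it region} is a subset of $\reals^d$ that equals the closure of its interior, and is defined by a Boolean combination of at most $s$ polynomial inequalities of degree at most $s$. Implicit constants may depend on $d$ and $s$. For a set $A$ of regions, put $Z_A=\bigcap_{p\in A}\partial p$, with $Z_\emptyset=\reals^d$. A family $\F$ is in {\it general position} if the following hold (see also Appendix~\ref{App:GenPos}).
\begin{itemize}
\item[(G1)] If $|A|$ is $d-2$ or $d-1$, then $\dim Z_A\leq d-|A|$.
\item[(G2)] No point lies on $d+1$ boundaries. Near a point that lies on $d$ boundaries, these boundaries are smooth hypersurfaces with linearly independent normals.
\end{itemize}

A {\it vertex} is a point of some $Z_T$ with $|T|=d$, and we say that $T$ {\it defines} it. Near the vertex, each region of $T$ occupies exactly one side of its boundary. The {\it level} of a point is the number of regions that contain it in their interior. We write $N(\F)$ for the number of vertices of level $0$, which are the vertices of the union. (Features of the union that are determined by fewer than $d$ regions number only $O(n^{d-1})$.)

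\smallskip
\noindent{\bf Grids.}
Let $A_1,\ldots,A_d$ be disjoint subfamilies of $\F$, called {\it rows}, each of size $m$. A {\it transversal} consists of one region from each row. The rows form an {\it $m$-grid} if, for each transversal, some point is interior to all of its members and lies in no other region of the rows. They form an {\it exposed $m$-grid} if each transversal defines a vertex that lies in no other region of the rows. By (G2), an exposed grid is a grid. Regions outside the rows play no role in either definition. Our main result is the following.

\begin{theorem}[Grid Theorem]\label{Thm:Grid}
For all $d,s,m$, and $\eps>0$ there is a constant $C$ with the following property. If $\F$ is a family of $n$ regions in general position in $\reals^d$ that contains no exposed $m$-grid, then $N(\F)\leq Cn^{d-1+\eps}$.
\end{theorem}

\begin{corollary}[Gap Theorem]\label{Cor:Gap}
Consider any class of families of regions in general position in $\reals^d$, with $s$ fixed, that is closed under taking subfamilies. Let $N(n)$ be the maximum of $N(\F)$ over its members of size at most $n$. Then either $N(n)=\Theta(n^d)$, or $N(n)=O(n^{d-1+\eps})$ for every $\eps>0$.
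\end{corollary}

\begin{proof}
If the class contains an exposed $m$-grid for every $m$, then $N(dm)\geq m^d$ for every $m$. Otherwise Theorem~\ref{Thm:Grid} applies.
\end{proof}

A family of regions in $\reals^k\times\reals^d$ can be viewed as a family of sets in $\reals^d$ that move with $k$ degrees of freedom. Its {\it snapshot} at $t\in\reals^k$ consists of its cross-sections with $\{t\}\times\reals^d$. Grids in a snapshot are defined as above, with $d$ rows, and here we also allow $d=1$.

\begin{theorem}\label{Thm:Kinetic}
Let $k,d\geq 1$, and let $\F$ be a family of $n$ regions in general position in $\reals^k\times\reals^d$. If no snapshot of $\F$ contains an $m$-grid, then $N(\F)=O(n^{k+d-1+\eps})$ for any $\eps>0$. The constant depends only on $k,d,s,m$, and $\eps$.
\end{theorem}

\noindent{\bf Sheets and arcs.}
Choose linear coordinates generically, so that $x_1$ takes distinct values at distinct vertices, $x_1$ is finite-to-one on each $Z_S$ with $|S|=d-1$, and $(x_1,x_2)$ is finite-to-one on each $Z_U$ with $|U|=d-2$.

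For each $U$ of size $d-2$ separately, partition $Z_U$ into $O(1)$ cells of a cylindrical algebraic decomposition \cite{BPR}. The two-dimensional cells are called {\it sheets}. A sheet projects homeomorphically onto an open set in the $x_1x_2$-plane, which meets each line $x_1=\mathrm{const}$ in an interval. We identify the sheet with this set.

For each $S$ of size $d-1$, remove $O(1)$ points from $Z_S$ so that the remainder splits into $O(1)$ disjoint {\it arcs} with two properties. Each arc is the graph of a continuous map over an open $x_1$-interval, and it lies in a single cell of $Z_U$ for each $U\subset S$ of size $d-2$. Fix a constant $b$ that bounds the number of arcs of any $Z_S$, and the number of vertices defined by any $d$-tuple. An arc of $Z_S$ meets the boundary of a region $q\notin S$ only in vertices, and at each of them it enters or leaves $q$. We say that $q$ {\it crosses} the arc there.

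An {\it edge} is the open portion of an arc between two consecutive vertices. The vertices and edges form a graph of maximum degree at most $2d$. The levels of adjacent vertices differ by at most $1$, and so do the levels of an edge and of its endpoints.

A vertex defined by $T$ is {\it regular} if two conditions hold. For each $S\subset T$ of size $d-1$, it lies on an arc of $Z_S$, and is neither the first nor the last vertex there. For each $U\subset T$ of size $d-2$, it lies in a sheet of $Z_U$. An edge is regular if both of its endpoints are.

\begin{lemma}\label{Lem:Irregular}
There are $O(n^{d-1})$ irregular vertices.
\end{lemma}

\begin{proof}
There are $O(n^{d-1})$ arcs, removed points, and zero-dimensional cells. It remains to count the vertices on a one-dimensional cell $c$ of some $Z_U$. For $p\notin U$, the set $c\cap\partial p$ consists of $O(1)$ points and intervals. A vertex on $c$ defined by $U\cup\{p,q\}$ is isolated in $c\cap\partial p\cap\partial q$, so it is a boundary point of $c\cap\partial p$ or of $c\cap\partial q$ within $c$. Each of the $O(n^{d-2})$ cells $c$ thus contains $O(n)$ vertices.
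\end{proof}

\noindent{\bf Sweeping a sheet.}
Let $\sigma$ be a sheet of $Z_U$. The {\it arcs of $\sigma$} are the arcs of the sets $Z_{U\cup\{p\}}$ that lie in $\sigma$. Two of them meet only in vertices, at most $b$ times, and cross whenever they meet.

Sweep $\sigma$ in the $x_1$-direction, and maintain the list of the arcs that meet the sweep line, sorted by $x_2$. The list changes at finitely many abscissae. At each of them, at most one pair of continuing arcs cross, and by (G2) these two arcs are adjacent just before they cross. We break the change into elementary {\it operations}. First comes the {\it swap} of that pair, if there is one. Then come the {\it deletions} of the arcs that end, and then the {\it insertions} of the arcs that begin, one arc at a time. A {\it moment} is a stage in the resulting sequence of operations.

The {\it distance} between two arcs at a given moment is the difference between their positions in the list. An operation occurs {\it within distance $H$} of an arc if it involves an arc at distance at most $H$ from it. (The distance is measured just after an insertion, and just before any other operation.) Each operation occurs within distance $H$ of at most $2H+2$ arcs.

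A regular edge on $Z_S$ lies in $d-1$ sheets, one for each $U\subset S$ of size $d-2$. In each of them its endpoints are swaps, and we say that the edge is {\it current} between these two swaps.

\section{From Large Unions to Typical Vertices}\label{Sec:Typical}

From here to the end of Section~\ref{Sec:Grid}, assume that Theorem~\ref{Thm:Grid} fails for some $d,s,m$, and $0<\eps<1$. Put $\lambda=d-1+\eps$. The ratio $N(\F)/|\F|^{\lambda}$ is then unbounded over families with no exposed $m$-grid. We replace each such family by a nonempty subfamily that maximizes this ratio. As $N(\F)=O(|\F|^d)$, this gives arbitrarily large families $\F$, with no exposed $m$-grid, that satisfy
\begin{equation}\label{Eq:Extremal}
N\geq n^{\lambda}\qquad\text{and}\qquad N(\F')\leq (|\F'|/n)^{\lambda}N\quad\text{for all }\F'\subseteq\F,
\end{equation}
where $n=|\F|$ and $N=N(\F)$.

\smallskip
\noindent{\bf Shallow vertices.}
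Let $N_{\leq k}$ be the number of vertices of level at most $k$. We apply the argument of Clarkson and Shor \cite{CS}. For $1\leq k<n$, put each region in a sample $\F'$ independently with probability $1/(k+1)$. A vertex of level at most $k$ becomes a vertex of the union of $\F'$ with probability $\Omega(k^{-d})$. The expectation of $|\F'|^\lambda$ is $O((n/k)^\lambda)$. Hence (\ref{Eq:Extremal}) gives
\begin{equation}\label{Eq:Shallow}
N_{\leq k}=O(k^{1-\eps}N).
\end{equation}
This also holds for $k\geq n$, since no vertex has level $n$ or more.

\smallskip
\noindent{\bf Width and traffic.}
Let $w$ be a regular vertex defined by $T$, and let $p\in T$. Starting at $w$, follow the arc of $Z_{T\setminus\{p\}}$ in the direction that enters $p$. Count the vertices that we pass in the interior of $p$ before the arc leaves $p$ or ends. The {\it width} of $w$ is the largest such count over $p\in T$.

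Let $e$ be a regular edge and let $H\geq 1$. Consider the operations, in all the sheets of $e$, that occur while $e$ is current and within distance $H$ of its arc. We call $e$ {\it $H$-disturbed} if one of them is an insertion or a deletion. The {\it traffic} $f_H(e)$ is the number of swaps among them.

\begin{lemma}\label{Lem:Charging}
For all $\rho,K,H\geq 1$, the following hold.
\begin{itemize}
\item[(i)] There are $O(Hn^{d-1})$ regular edges that are $H$-disturbed.
\item[(ii)] There are $O_\rho(K^{-\eps}N)$ regular vertices of level at most $\rho$ and width at least $K$.
\item[(iii)] The sum of $f_H(e)$ over the regular edges of level at most $\rho$ is $O_\rho(H^{2-\eps}N)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) There are $O(n^{d-1})$ insertions and deletions in all the sheets together, and each disturbs at most $2H+2$ edges.

(ii) Charge each such vertex to the first $K$ vertices of a walk that witnesses its width. They have level at most $\rho+K$. Suppose that a vertex is charged by $w_1,\ldots,w_t$ along the same arc and from the same side, with $w_1$ nearest to it. Let $p_i$ be the region entered at $w_i$. For $i<i'$, the vertex $w_i$ lies on $\partial p_i$ and in the interior of $p_{i'}$. The regions $p_i$ are therefore distinct, and $w_1$ has level at least $t-1$. Hence each vertex is charged at most $2d(\rho+1)$ times. The number of charging vertices is thus $O_\rho(N_{\leq\rho+K}/K)$, and (\ref{Eq:Shallow}) applies.

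(iii) Consider a swap counted in $f_H(e)$. Just before it, a segment of the sweep line joins $e$ to one of the swapped arcs and meets at most $H+1$ arcs. Along this segment the level changes only at arcs. Every region whose interior contains the swap vertex also contains the nearby end of the segment, so the vertex has level at most $\rho+H+2$. Each vertex is a swap in at most $\binom d2$ sheets, and in each of them it is counted by at most $2H+2$ edges. The sum is therefore $O(HN_{\leq\rho+H+2})$, and (\ref{Eq:Shallow}) applies again.
\end{proof}

Let $B_\rho(v)$ consist of the vertices at graph distance at most $\rho$ from $v$, and of the edges between them.

\begin{proposition}\label{Prop:Typical}
There are constants $K_\rho$ and $C_\rho$, for $\rho\geq 1$, with the following property. For every $L$ there are a family $\F_L$ with no exposed $m$-grid, and a vertex $v_L$ of its union, such that for all $\rho,H\leq L$:
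\begin{itemize}
\item[(a)] every vertex of $B_\rho(v_L)$ is regular and has width less than $K_\rho$;
\item[(b)] no edge $e$ of $B_\rho(v_L)$ is $H$-disturbed, and each satisfies $f_H(e)\leq C_\rho H^{2-\eps/2}$.
\end{itemize}
\end{proposition}

\begin{proof}
Take a family that satisfies (\ref{Eq:Extremal}), and choose $v$ uniformly among the $N$ vertices of its union. All the members of $B_\rho(v)$ have level at most $\rho+1$, and any given vertex or edge belongs to $B_\rho(v)$ with probability $O_\rho(1/N)$.

By Lemma~\ref{Lem:Charging}(ii), we can fix $K_\rho$ so that $B_\rho(v)$ contains a regular vertex of width at least $K_\rho$ with probability at most $2^{-\rho-2}$. By Lemma~\ref{Lem:Charging}(iii) and Markov's inequality, $B_\rho(v)$ contains a regular edge with $f_H(e)>\frac14C_\rho H^{2-\eps/2}$ with probability $O_\rho(H^{-\eps/2}/C_\rho)$. Fix $C_\rho$ so that the sum of these probabilities over all powers of two $H$ is at most $2^{-\rho-2}$. The other values of $H$ are covered by the monotonicity of $f_H$.

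The total probability of these events, over all $\rho$, is at most $1/2$. By Lemmas~\ref{Lem:Irregular} and~\ref{Lem:Charging}(i), $B_L(v)$ contains an irregular vertex or an $L$-disturbed edge with probability $O_L(n^{-\eps})$. This is less than $1/2$ if $n$ is large enough.
\end{proof}

\noindent{\bf Passing to the limit.}
To avoid a long hierarchy of constants, we let $L$ tend to infinity along a nonprincipal ultrafilter. Thus a region, vertex, arc, or moment now means a sequence of such objects, one for each $\F_L$. A statement about finitely many of them is said to hold if the set of indices $L$ for which it holds belongs to the ultrafilter. A sequence of nonnegative integers is either equal in this sense to an ordinary integer, and is then called {\it finite}, or it exceeds every ordinary integer. The parameters $H,R,M,\ldots$ below are ordinary integers, and $o(\cdot)$ refers to their tending to infinity.

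A vertex is {\it near} if its graph distance from $v=(v_L)$ is finite, and an edge is near if its endpoints are. Proposition~\ref{Prop:Typical} gives the following properties, which are all that we use from now on.
\begin{itemize}
\item[\bf (T1)] Every near vertex is regular, and has finite level and finite width.
\item[\bf (T2)] While a near edge is current, no insertion or deletion occurs within finite distance of its arc.
\item[\bf (T3)] For every near edge $e$, the traffic $f_H(e)$ is finite for each $H$, and $f_H(e)=o(H^2)$.
\end{itemize}
We will construct an exposed $m$-grid. Since it involves only finitely many regions and vertices, it is then present in some $\F_L$, which is a contradiction.

\section{Fans of Rays}\label{Sec:Fans}

Throughout this section we work in one sheet $\sigma$.

\subsection{Tracks and windows}

A {\it track} is a finite path of near edges, on arcs of $\sigma$, along which $x_1$ increases. Its {\it lifetime} lasts from its first swap to its last one. During this period it occupies the list position of the arc of its current edge. The {\it height} of an arc, relative to the track, is the position of the arc minus that of the track.

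\begin{lemma}\label{Lem:Persist}
If two tracks are at finite distance at some moment, then their distance has a finite upper bound throughout their common lifetime.
\end{lemma}

\begin{proof}
The distance changes by at most $2$ at each of the finitely many vertices of the tracks. Otherwise it changes only when an arc is inserted or deleted between them. The first such operation after the given moment would occur within finite distance of a current near edge, contrary to (T2). The same holds for the last such operation before that moment.
\end{proof}

The {\it upper $h$-window} of a track consists, at each moment, of the arcs at heights $1,\ldots,h$. It is {\it full} if there are $h$ such arcs. An arc is {\it permanent} if it belongs to the window throughout the lifetime of the track, and {\it transient} if it belongs to the window at some moments but not at all of them. Lower windows are defined symmetrically.

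\begin{lemma}\label{Lem:Window}
Fix a track. For each $R$ there is an $h\in[2R,3R]$ such that its upper $h$-window has only $o(R)$ transient arcs. The same holds for lower windows.
\end{lemma}

\begin{proof}
By (T3), there are $o(R^2)$ swaps within distance $3R+1$ of the track during its lifetime. So for some $h\in[2R,3R]$, only $o(R)$ swaps exchange the arcs at heights $h$ and $h+1$. By (T2), the content of the window changes only at these swaps and at the finitely many vertices of the track, each time by $O(1)$ arcs.
\end{proof}

\subsection{Fans: the key properties}

A {\it ray} $\gamma$ starts at a near vertex and follows one of its arcs in the direction of increasing $x_1$. It consists of the edges and vertices reached in finitely many steps. By (T1), it has infinitely many vertices, all of them near. Let $X_R(\gamma)$ be the set of regions that cross $\gamma$ at the first $R$ vertices after its start. Then $R/b\leq|X_R(\gamma)|\leq R$. We say that a region {\it crosses} $\gamma$ if it belongs to $X_R(\gamma)$ for some $R$.

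Two near vertices are {\it linked} along an arc if both lie on it, finitely many steps apart. A {\it fan} is a finite set of rays on arcs of $\sigma$ that belong to distinct regions, whose starting vertices are pairwise linked along one further arc of $\sigma$, called the {\it base}. The {\it vertices of the fan} are the vertices of its rays.

A ray {\it passes} a vertex if one of its own vertices has a larger abscissa. A ray of the fan is {\it slow} if it passes every vertex of the fan, and {\it fast} otherwise. The sets of fan vertices passed by the various rays are nested, and every vertex is passed by its own ray. Hence there is at least one slow ray.

Form a {\it reference path} $\Gamma$ as follows. Begin on the base, one edge before the leftmost starting vertex, follow the base to the start of a fixed slow ray, and continue along that ray. Every finite initial portion of $\Gamma$ is a track, and all heights below are relative to $\Gamma$. By Lemma~\ref{Lem:Persist}, any finite initial portion of a ray of the fan stays at bounded height, because it can be extended backwards along the base to a track that shares its first edge with $\Gamma$.

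Since the fan is finite, one finite initial portion $\Gamma_0$ of $\Gamma$ has a lifetime that contains all the vertices of all the fast rays. These vertices are swaps. By (T3), for each $H$, only finitely many of them occur within distance $H$ of $\Gamma_0$. By (T2), the height of a fast ray changes by at most $1$ at each of its vertices, apart from a bounded total change at the vertices of $\Gamma_0$. It follows that its height tends either to $+\infty$ or to $-\infty$, and we call the ray {\it rising} or {\it falling}, respectively. Moreover, its height during the first $R$ steps is at most $R+O(1)$ in absolute value. In this section, implicit constants may depend on the fan.

The next two lemmas show that rays of the same type share their crossing regions.

\begin{lemma}\label{Lem:Slow}
The slow rays of a fan can be linearly ordered so that the following holds for all but finitely many regions $q$. If $q$ crosses a slow ray $\gamma$, then it crosses all the slow rays that precede $\gamma$, or all those that follow $\gamma$.
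\end{lemma}

\begin{proof}
Two rays share at most $b$ vertices. So there is a moment $\tau$, just after some vertex of the fan, by which all the slow rays have started and after which no two of them share a vertex. Order them by their positions at $\tau$, and call the part of the list between the lowest and the highest of them the {\it band}. Exclude the finitely many regions that cross a slow ray before $\tau$, or that have an arc in the band at $\tau$.

Let $q$ be any other region, and let its arc $\beta$ cross $\gamma$ at a moment $\tau'$. Every slow ray passes this vertex. Hence, between $\tau$ and $\tau'$, the slow rays are portions of tracks, they keep their order, and the band has bounded size.

If $\beta$ is outside the band just before $\tau'$, then $\gamma$ is the lowest or the highest slow ray, and the claim is vacuous. Otherwise $\beta$ has entered the band after $\tau$. By (T2) it was not inserted there, so it entered by crossing the highest or the lowest slow ray. On its way from there to $\gamma$, it crossed every slow ray on that side of $\gamma$.
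\end{proof}

\begin{lemma}\label{Lem:Fast}
If two rays $\gamma,\gamma'$ of a fan are both rising or both falling, then
$$|X_R(\gamma)\setminus X_{4bR}(\gamma')|=o(R).$$
\end{lemma}

\begin{proof}
Assume that both are rising. Let $R$ be large, and take the upper $h$-window of $\Gamma_0$ provided by Lemma~\ref{Lem:Window}.

The ray $\gamma'$ reaches height greater than $h$ after finitely many steps. Until it first does so, all but $O(1)$ of its crossings are with permanent or transient arcs, because its height tends to $+\infty$. There are at most $h+o(R)$ such arcs, so this takes at most $b(h+o(R))+O(1)\leq 4bR$ steps. At the end of these steps $\gamma'$ is above every permanent arc, whereas at its start it is below all but $O(1)$ of them. Hence the regions of all but $O(1)$ permanent arcs belong to $X_{4bR}(\gamma')$.

During its first $R$ steps, $\gamma$ has height at most $R+O(1)<h-1$. So all but $O(1)$ of its first $R$ crossings are with permanent or transient arcs. Only $o(R)$ arcs are transient, and the lemma follows.
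\end{proof}

We will need the crossings with one region to serve as the starting vertices of a new fan. This is ensured by the following lemma, whose bound does not depend on the number of rays.

\begin{lemma}\label{Lem:Linked}
The vertices at which a fixed region $q$ crosses the rays of a fan can be split into at most $b^*=b(2b+1)$ classes, so that the vertices of each class are pairwise linked along one arc of $q$ in $\sigma$.
\end{lemma}

\begin{proof}
The region $q$ has at most $b$ arcs in $\sigma$. Fix one of them, $\beta$. Being linked along $\beta$ is an equivalence relation. Let $w_1,\ldots,w_t$ be pairwise inequivalent fan vertices on $\beta$, from left to right. It suffices to show that $t\leq 2b+1$.

Take a finite initial portion of $\Gamma$ whose lifetime contains these vertices. At each $w_i$, the height of $\beta$ lies in $[-c,c]$, for some finite $c$. Between $w_i$ and $w_{i+1}$, the arc $\beta$ has infinitely many near vertices, all of them swaps. By (T3), it therefore leaves every bounded range of heights during that period.

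Apply Lemma~\ref{Lem:Window} to this track, for both upper and lower windows, with $R$ sufficiently large. If the upper window is ever full, it has at least $2R-o(R)>tc$ permanent arcs. One of them, $\beta^+$, then has height greater than $c$ at each of $w_1,\ldots,w_t$. Choose $\beta^-$ symmetrically if the lower window is ever full.

Between $w_i$ and $w_{i+1}$, the arc $\beta$ moves beyond one of the two windows. That window is then full, and $\beta$ has crossed $\beta^+$ or $\beta^-$. There are at most $2b$ such crossings, so $t-1\leq 2b$.
\end{proof}

\section{Proof of Theorem \ref{Thm:Grid}}\label{Sec:Grid}

\noindent{\bf Frames.}
Write $[M]=\{1,\ldots,M\}$. A {\it line in direction $i$} in $[M]^j$ is obtained by fixing all the coordinates except the $i$-th. A {\it box of size $M'$} is a product of $j$ subsets of $[M]$, each of size $M'$.

For $0\leq j\leq d$, a {\it $j$-frame of size $M$} consists of rows $A_i=\{p_{i,1},\ldots,p_{i,M}\}$ for $1\leq i\leq j$, a set $F$ of $d-j$ further regions, and a near vertex $w(a)$ for each $a\in[M]^j$. All these regions are distinct, and the following conditions hold.
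\begin{itemize}
\item[\bf (F1)] The vertex $w(a)$ is defined by $T(a)=\{p_{1,a_1},\ldots,p_{j,a_j}\}\cup F$, and lies in no other region of the rows.
\item[\bf (F2)] On each line in direction $i$, the vertices $w(a)$ are pairwise linked along an arc of $Z_{T(a)\setminus\{p_{i,a_i}\}}$.
\end{itemize}

The vertex $v$, with its defining regions, is a $0$-frame of every size. The rows of a $d$-frame of size $m$ form an exposed $m$-grid. Theorem~\ref{Thm:Grid} therefore follows from the next proposition.

\begin{proposition}\label{Prop:Extend}
Let $j<d$. If there are $j$-frames of every size, then there are $(j+1)$-frames of every size.
\end{proposition}

\begin{proof}
Let $M_0$ be the desired size. Choose an odd $M_1$ sufficiently large in terms of $M_0$, and choose $M_2$ sufficiently large in terms of $M_1$. Take a $j$-frame of size $M_2$ and a region $u\in F$. For each $a$, let $\gamma_a$ be the ray that starts at $w(a)$ and follows $Z_{T(a)\setminus\{u\}}$.

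Consider a line in direction $i$. The set $U=T(a)\setminus\{p_{i,a_i},u\}$ is the same for all its points $a$. The arc provided by (F2) contains regular vertices, so it lies in a sheet of $Z_U$. The rays $\gamma_a$ of the line start on this arc, so they lie in the same sheet. Thus {\it the rays of each line form a fan}. (When $j=0$ there is a single ray and there are no lines, and Steps 1--3 below merely say that infinitely many regions cross this ray.)

\smallskip
\noindent{\bf Step 1: Making the fans uniform.}
Color each $a$ by the $j$ types (slow, rising, or falling) of $\gamma_a$ in its $j$ fans. Color each pair of slow rays of a common line according to whether their order in Lemma~\ref{Lem:Slow} agrees with the order of their indices. By the product Ramsey theorem \cite{GRS}, there is a box of size $M_1$ in which the type depends only on the direction, and in which the order along each line in a slow direction is monotone in the index. Rename this box $[M_1]^j$, and let $a^*$ be its center.

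\smallskip
\noindent{\bf Step 2: Regions that cross many rays.}
Let $Y$ be the set of points that agree with $a^*$ in all the slow directions. Each $a\in Y$ is reached from $a^*$ by at most $j$ moves along lines in rising or falling directions. Applying Lemma~\ref{Lem:Fast} to each move, we get
$$\bigl|X_R(\gamma_{a^*})\setminus X_{(4b)^jR}(\gamma_a)\bigr|=o(R).$$
Since $Y$ is finite and $|X_R(\gamma_{a^*})|\geq R/b$, infinitely many regions cross all the rays $\gamma_a$ with $a\in Y$.

Discard the regions that are exceptional in Lemma~\ref{Lem:Slow} for some line. Discard also the regions that contain some vertex $w(a)$. By (T1), only finitely many regions are discarded. Let $q$ be one of those that remain.

We enlarge $Y$ by treating the slow directions one at a time. When a direction is treated, each point of the current set has the middle coordinate in that direction. By Lemma~\ref{Lem:Slow}, $q$ crosses at least $M_1/2$ rays of the line through this point. These lines are disjoint, so the set grows by a factor of at least $M_1/2$. In the end we find that $q$ crosses at least $2^{-j}M_1^j$ of the rays.

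\smallskip
\noindent{\bf Step 3: Extracting a box.}
For each such ray $\gamma_a$, choose a vertex $w(a,q)$ at which $q$ crosses it. Number the classes of Lemma~\ref{Lem:Linked} in each fan, and label $a$ with the numbers of the classes of $w(a,q)$ in its $j$ fans. At least $(2b^*)^{-j}M_1^j$ points receive the same label. This density does not depend on $M_1$. By the theorem of Erd\H{o}s on complete partite subhypergraphs \cite{Erdos}, these points contain a box of size $M_0$. On each line of this box, the vertices $w(a,q)$ are pairwise linked along an arc of $Z_{U\cup\{q\}}$, with $U$ as above.

There are only finitely many boxes, so the same box is obtained for an infinite set $Q$ of regions $q$. Restrict the rows to this box, and rename it $[M_0]^j$.

\smallskip
\noindent{\bf Step 4: Keeping the crossings uncovered.}
A region that does not contain $w(a)$ contains only finitely many vertices of $\gamma_a$. Indeed, the ray enters it at most $b$ times, each time at a near vertex. That vertex has finite width, so the ray leaves the region after finitely many steps. This applies to all the regions of $Q$ and, by (F1), to the row regions outside $T(a)$.

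We now choose $q_1,\ldots,q_{M_0}\in Q$ successively. Suppose that $q_1,\ldots,q_{l-1}$ have been chosen. Take $R$ so large that, for every $a$, the first $R$ vertices after the start of $\gamma_a$ include all its vertices that lie in one of $q_1,\ldots,q_{l-1}$, or in a row region outside $T(a)$. In particular, they include $w(a,q_1),\ldots,w(a,q_{l-1})$. Choose $q_l\in Q$ outside the finite set $\bigcup_aX_R(\gamma_a)$.

The vertex $w(a,q_l)$ comes after the first $R$ vertices of $\gamma_a$, so it lies in none of the regions just listed. Conversely, $q_l$ does not contain $w(a)$, and its boundary does not meet the first $R$ steps of $\gamma_a$. So $q_l$ contains none of $w(a,q_1),\ldots,w(a,q_{l-1})$.

Add the row $\{q_1,\ldots,q_{M_0}\}$, remove $u$ from $F$, and assign the vertex $w(a,q_l)$ to the index $(a,l)$. We have just verified (F1). Condition (F2) holds in the first $j$ directions by Step 3. It holds in the new direction because the vertices $w(a,q_l)$, for a fixed $a$, lie on the ray $\gamma_a$. We have obtained a $(j+1)$-frame of size $M_0$.
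\end{proof}

This completes the proof of Theorem~\ref{Thm:Grid}. Because of the passage to the limit, the proof gives no explicit value for the constant $C$.

\section{From Moving Regions to Static Grids}\label{Sec:Moving}

We show that a hyperplane section of a large grid, taken at a suitable position, loses only one row. For use in Section~\ref{Sec:Fat}, we work with a slightly more flexible notion.

\smallskip
\noindent{\bf Patterns.}
An {\it $r$-pattern of size $M$} consists of pairs of semi-algebraic sets $S^-_{i,l}\subseteq S^+_{i,l}$ of bounded description complexity, for $i\in[r]$ and $l\in[M]$, and of points $x(a)$, for $a\in[M]^r$, such that
$$x(a)\in S^-_{i,a_i}\qquad\text{and}\qquad x(a)\notin S^+_{i,l}\quad\text{for }l\neq a_i .$$
A grid is a pattern in which the outer sets $S^+$ are the regions and the inner sets $S^-$ are their interiors.

A linear functional $\varphi$ is {\it led by row $i$} if $\varphi(x(a))\leq\varphi(x(a'))$ whenever $a_i<a'_i$, or if this holds for $-\varphi$. The lexicographic Ramsey theorem of Fishburn and Graham \cite{FG} implies the following. For every $r$ and $M$, every sufficiently large $r$-pattern has a subpattern of size $M$ in which a given $\varphi$ is led by some row. (Ties among the values of $\varphi$ are broken arbitrarily.) This property is inherited by further subpatterns.

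\begin{lemma}\label{Lem:Slice}
Let $r\geq 2$, and let $M$ be sufficiently large in terms of $m$, $r$, the dimension, and the description complexity. Suppose that $\varphi$ is led by row $i$ in an $r$-pattern of size $M$. Then there is a hyperplane $\varphi=c$ in which the cross-sections of the first $m$ pairs of each of the other rows form an $(r-1)$-pattern of size $m$, with suitable new points.
\end{lemma}

\begin{proof}
Assume that $i=r$. For $a\in[m]^{r-1}$, put
$$\Omega_a=\bigcap_{j<r}\Bigl(S^-_{j,a_j}\setminus\bigcup_{l\in[m]\setminus\{a_j\}}S^+_{j,l}\Bigr).$$
The number of connected components of $\Omega_a$ is bounded independently of $M$, and $x(a,l)\in\Omega_a$ for every $l\in[M]$. By the pigeonhole principle, there are $l<l'$ such that $x(a,l)$ and $x(a,l')$ lie in the same component of $\Omega_a$, for all $a$ simultaneously. Since $\varphi$ is led by row $r$, some number $c$ weakly separates all the values $\varphi(x(a,l))$ from all the values $\varphi(x(a,l'))$. Each $\Omega_a$ then meets the hyperplane $\varphi=c$.
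\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Kinetic}]
Suppose that $\F$ contains a sufficiently large grid in $\reals^k\times\reals^d$. Apply the Fishburn--Graham theorem and Lemma~\ref{Lem:Slice} to the $k$ coordinates of $t$, one after another. We obtain a $d$-pattern of size $m$ in one snapshot. An interior point of a region is also an interior point of its cross-section, so this pattern is an $m$-grid, contrary to the assumption. Hence Theorem~\ref{Thm:Grid} applies in $\reals^{k+d}$.
\end{proof}

\noindent{\bf Envelopes and sandwiches.}
Suppose that the complement of each region in $\reals^d$ meets each vertical line in an interval, possibly empty or unbounded. No vertical line then contains a $3$-grid, since no region contains the middle one of three points on the line while missing the other two. Theorem~\ref{Thm:Kinetic}, with one-dimensional snapshots, gives the bound $O(n^{d-1+\eps})$. This recovers the bound of \cite{HS,Sharir} for envelopes of continuous functions, and extends the bounds of \cite{ASS,KS}, for the region between two such envelopes, to every dimension.

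\smallskip
\noindent{\bf Using known static bounds.}
An $m$-grid in general position has a subfamily whose union has $\Omega(m^d)$ vertices, for large $m$. This is a standard count. The arrangement of the grid has at least $m^d$ cells of level $d$, and only $O(m^{d-1})$ cells have no vertex on their boundary, since such cells can be charged to features of fewer than $d$ regions \cite{SA}. Each vertex is incident to at most $2^d$ cells. So there are $\Omega(m^d)$ vertices of level at most $d$, and a random half of the regions exposes a constant fraction of them in expectation.

A grid also survives small translations of its members, which bring it into general position. Hence the hypothesis of Theorem~\ref{Thm:Kinetic} holds whenever the snapshots belong to a hereditary class that is closed under such translations and has union complexity $o(n^d)$.

For example, the static bound of \cite{Ezra} implies that the union of $n$ cylinders in $\reals^3$, whose axes and radii vary algebraically with time, undergoes $O(n^{3+\eps})$ changes. Likewise, let a convex polytope translate and rotate in $\reals^3$ among $n$ disjoint convex polytopes, all of constant size. Cover the rotation group by finitely many semi-algebraic copies of $\reals^3$. The static bound of \cite{ArS} then implies that the six-dimensional free space has $O(n^{5+\eps})$ vertices. Both statements assume general position.

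\section{Fat Objects}\label{Sec:Fat}

Our last example shows how grids can be excluded directly, with no counting. Call a compact set $S$ {\it $\alpha$-fat}, for $0<\alpha\leq 1$, if for every $x\in S$ there is a unit vector $u$ such that $S$ contains the ball $B(x+tu,\alpha t)$ for all $0\leq t\leq\alpha\diam S$. Convex bodies of bounded aspect ratio have this property.

\begin{proposition}\label{Prop:Fat}
For all $d\geq 1$, $s$, and $\alpha$, there is an $m$ such that no family of $\alpha$-fat semi-algebraic sets of description complexity at most $s$ in $\reals^d$ contains an $m$-grid.
\end{proposition}

\begin{proof}
Call a pattern {\it $\beta$-pointed} if each row $i$ has a unit vector $u_i$ with the following property. For each pair $(S^-,S^+)$ of the row, and each $x\in S^-$, the set $S^+$ contains $B(x+tu_i,\beta t)$ for all $0\leq t\leq\beta\diam S^-$. We refer to the union of these balls as a cone, and to the upper limit of $t$ as its length.

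A large grid of $\alpha$-fat sets yields a large $(\alpha/2)$-pointed $d$-pattern. To see this, approximate the vectors $u$ by a finite $(\alpha/2)$-net, and use the product Ramsey theorem to make the approximating vector $u_i$ depend only on the row. Let $S^+$ be the given set, and let $S^-$ consist of its points that have a cone of length $\alpha\diam S^+$ in direction $u_i$. The complexity stays bounded, by quantifier elimination. We may assume that $d\geq 2$. (For $d=1$, a fat set is a union of boundedly many intervals, each of length at least $\alpha\diam S$, and such sets can form large one-dimensional grids; so the proposition is claimed, and used below, only for $d\geq 2$.)

\smallskip
\noindent{\bf Reducing the dimension.}
Take a sufficiently large $\beta$-pointed $e$-pattern in $\reals^e$, with $e\geq 2$. For each row $i$, choose a unit functional that vanishes on all $u_j$ with $j\neq i$. Perturb it to a basis $\Phi_i$ of $e$ unit functionals such that
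$$|\varphi(u_j)|\leq\beta/2\quad(\varphi\in\Phi_i,\ j\neq i),\qquad\quad\max_{\varphi\in\Phi_i}|\varphi(y)|\geq\kappa|y|\quad(y\in\reals^e),$$
where $\kappa>0$ depends only on $\beta$ and $e$. Pass to a subpattern, of large size $M$, in which each of these $e^2$ functionals is led by some row.

Call $x(a)$ {\it inner} if $a\in\{2,\ldots,M-1\}^e$. Let $\Delta$ be the largest length of the range of one of our functionals on the inner points. The inner points are distinct, so $\Delta>0$, and they lie in a ball $D$ of radius $\Delta/\kappa$. Let $i$ be the row that leads a functional attaining $\Delta$. The two extreme points of every line in direction $i$ are then at distance at least $\Delta$. In particular, each inner set of a row $j\neq i$ has diameter at least $\Delta$.

We claim that some $\varphi\in\Phi_i$ is led by row $i$. Suppose that $\varphi$ is led by a row $j\neq i$. Its ranges on the layers $a_j=3,\ldots,M-2$ are non-overlapping intervals within its range on the inner points. So at most $1/\kappa$ of them have length $\kappa\Delta$ or more. If the claim fails and $M>4+e/\kappa$, we can therefore choose a line in direction $i$ on which every $\varphi\in\Phi_i$ varies by less than $\kappa\Delta$. Its extreme points are at distance less than $\Delta$, a contradiction.

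Keep only the inner points, intersect the inner sets with $D$, and apply Lemma~\ref{Lem:Slice} to this $\varphi$. Replace each $u_j$, for $j\neq i$, by its normalized projection onto the hyperplane. As $|\varphi(u_j)|\leq\beta/2$, we get a $(\beta/2)$-pointed $(e-1)$-pattern in dimension $e-1$, of any prescribed size. Its points lie in $D$, and its cones can be taken to have length at least $\beta\Delta/2$.

\smallskip
\noindent{\bf Wrap up.}
After $d-1$ reductions we have a single row on a line. With the values of $\beta,\kappa,\Delta$ from the last reduction, its points lie in an interval of length $2\Delta/\kappa$. If there are more than $1+4/(\kappa\beta)$ of them, two are within distance $\beta\Delta/2$. One of these lies in the cone of the other, and hence in its outer set. This contradicts the definition of a pattern.
\end{proof}

\begin{corollary}\label{Cor:Fat}
Let $d\geq 2$. The union of $n$ $\alpha$-fat regions in general position in $\reals^d$ has $O(n^{d-1+\eps})$ vertices. If $n$ regions in general position in $\reals^k\times\reals^d$ have $\alpha$-fat cross-sections in every snapshot, then their union has $O(n^{k+d-1+\eps})$ vertices.
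\end{corollary}

For instance, a line in $\reals^d$ is specified by its direction and by a point of a $(d-1)$-dimensional space, and projections of fat convex bodies are fat. So for $d\geq 3$, the space of lines that avoid $n$ fat convex bodies of constant complexity, in general position, has $O(n^{2d-3+\eps})$ vertices. For balls in $\reals^3$ this is a theorem of Rubin \cite{RubinLines}.

\appendix
\section{The General Position Assumption}\label{App:GenPos}

Conditions (G1) and (G2) can be achieved by arbitrarily small generic translations of the regions. Indeed, partition each boundary into finitely many smooth semi-algebraic strata, so that the points near which the boundary is not a smooth hypersurface lie in strata of dimension at most $d-2$. By Sard's theorem, for almost all translations, strata of distinct regions meet transversally. Their codimensions then add up, which gives both conditions.

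The same argument works with any transitive Lie group action in place of the translations. In particular, in the space of placements of a rigid body, and in the space of lines, general position is achieved by generic small rigid motions of the obstacles. No assumption is made on how the pieces of a single boundary meet one another.

\begin{thebibliography}{99}\small

\bibitem{AES} P.~K. Agarwal, E. Ezra, and M. Sharir, Nearly-tight bounds for vertical decomposition in three and four dimensions, arXiv:2605.09234, 2026.

\bibitem{APS} P.~K. Agarwal, J. Pach, and M. Sharir, State of the union (of geometric objects), in {\it Surveys on Discrete and Computational Geometry}, Contemp. Math. 453, AMS, 2008.

\bibitem{ASS} P.~K. Agarwal, O. Schwarzkopf, and M. Sharir, The overlay of lower envelopes and its applications, {\it Discrete Comput. Geom.} 15 (1996).

\bibitem{ABES} B. Aronov, M. de Berg, E. Ezra, and M. Sharir, Improved bounds for the union of locally fat objects in the plane, {\it SIAM J. Comput.} 43 (2014).

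\bibitem{AEKS} B. Aronov, A. Efrat, V. Koltun, and M. Sharir, On the union of $\kappa$-round objects in three and four dimensions, {\it Discrete Comput. Geom.} 36 (2006).

\bibitem{ArS} B. Aronov and M. Sharir, On translational motion planning of a convex polyhedron in 3-space, {\it SIAM J. Comput.} 26 (1997).

\bibitem{BPR} S. Basu, R. Pollack, and M.-F. Roy, {\it Algorithms in Real Algebraic Geometry}, 2nd ed., Springer, 2006.

\bibitem{BEG} M. de Berg, H. Everett, and L.~J. Guibas, The union of moving polygonal pseudodiscs: combinatorial bounds and applications, {\it Comput. Geom.} 11 (1998).

\bibitem{CKS} T.~M. Chan, C. Keller, and S. Smorodinsky, On Zarankiewicz's problem for intersection hypergraphs of geometric objects, arXiv:2412.06490, 2024.

\bibitem{CS} K.~L. Clarkson and P.~W. Shor, Applications of random sampling in computational geometry, II, {\it Discrete Comput. Geom.} 4 (1989).

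\bibitem{Do} T. Do, Zarankiewicz's problem for semi-algebraic hypergraphs, arXiv:1705.01979, 2017.

\bibitem{Erdos} P. Erd\H{o}s, On extremal problems of graphs and generalized graphs, {\it Israel J. Math.} 2 (1964).

\bibitem{Ezra} E. Ezra, On the union of cylinders in three dimensions, {\it Discrete Comput. Geom.} 45 (2011).

\bibitem{ES} E. Ezra and M. Sharir, On the union of fat tetrahedra in three dimensions, {\it J. ACM} 57 (2009).

\bibitem{FG} P.~C. Fishburn and R.~L. Graham, Lexicographic Ramsey numbers, {\it J. Combin. Theory Ser. A} 62 (1993).

\bibitem{FP} J. Fox and J. Pach, A separator theorem for string graphs and its applications, {\it Combin. Probab. Comput.} 19 (2010).

\bibitem{GP} J.~E. Goodman and R. Pollack, Allowable sequences and order types in discrete and computational geometry, in {\it New Trends in Discrete and Computational Geometry}, Springer, 1993.

\bibitem{GRS} R.~L. Graham, B.~L. Rothschild, and J.~H. Spencer, {\it Ramsey Theory}, 2nd ed., Wiley, 1990.

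\bibitem{HS} D. Halperin and M. Sharir, New bounds for lower envelopes in three dimensions, with applications to visibility in terrains, {\it Discrete Comput. Geom.} 12 (1994).

\bibitem{KLPS} K. Kedem, R. Livne, J. Pach, and M. Sharir, On the union of Jordan regions and collision-free translational motion amidst polygonal obstacles, {\it Discrete Comput. Geom.} 1 (1986).

\bibitem{KS} V. Koltun and M. Sharir, The partition technique for overlays of envelopes, {\it SIAM J. Comput.} 32 (2003).

\bibitem{MP} N.~H. Mustafa and J. Pach, On the Zarankiewicz problem for intersection hypergraphs, {\it J. Combin. Theory Ser. A} 141 (2016).

\bibitem{RubinLines} N. Rubin, Lines avoiding balls in three dimensions revisited, {\it Discrete Comput. Geom.} 48 (2012).

\bibitem{Rubin} N. Rubin, On kinetic Delaunay triangulations: a near quadratic bound for unit speed motions, {\it J. ACM} 62 (2015); arXiv:1312.2194.

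\bibitem{Sharir} M. Sharir, Almost tight upper bounds for lower envelopes in higher dimensions, {\it Discrete Comput. Geom.} 12 (1994).

\bibitem{SA} M. Sharir and P.~K. Agarwal, {\it Davenport--Schinzel Sequences and Their Geometric Applications}, Cambridge University Press, 1995.

\end{thebibliography}

\medskip
\noindent{\bf Correction.} The hypothesis ``$d\geq 1$'' in Proposition~\ref{Prop:Fat} should read ``$d\geq 2$''. The statement is false for $d=1$, where disjoint intervals form arbitrarily large grids. It is proved and used only for $d\geq 2$.

\end{document}
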